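\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{xple}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Dih}{Dih}

\begin{document}

\title[Torsion-free lattices with only finite actions]{Existence of torsion-free lattices with only finite actions on a given manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57S25, 22E40, 55M20, 20H15}
\keywords{Groups of homeomorphisms, fixed points, Zimmer's conjecture, flat manifolds}

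\begin{abstract}
Let $M$ be a compact manifold. For all large $n$, we construct a torsion-free subgroup of finite index in $\SL_n(\Z)$, and torsion-free cocompact lattices in $\SL_n(\R)$, all of whose actions by homeomorphisms on $M$ have finite image. The obstruction comes from a linking class, and is already carried by the fundamental group of a closed flat manifold.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Mann and Su \cite{MS}, which grew out of Smith theory, the group $(\Z/2)^r$ acts faithfully on a given compact manifold $M$ only for bounded $r$. Combined with the normal subgroup theorem of Margulis, this shows that every action of $\SL_n(\Z)$ by homeomorphisms on $M$ has finite image once $n$ is large. For spheres and Euclidean spaces the optimal bound is due to Bridson and Vogtmann \cite{BV}. The topological form of Zimmer's conjecture (see \cite{Wei}) predicts that torsion is not needed:

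\begin{quote}
Let $M$ be a compact manifold of dimension $m\geq1$ and $\Gamma$ a lattice in $\SL_n(\R)$, with $n\geq m+2$. Does every action of $\Gamma$ by homeomorphisms on $M$ have finite image?
\end{quote}

The answer is yes on the circle \cite{Wit,DH}, and for $C^2$ actions of cocompact lattices and of finite index subgroups of $\SL_n(\Z)$ \cite{BFH1,BFH2}. For arbitrary homeomorphisms in dimension at least two, all the positive answers known to us rest on finite subgroups. We know of no torsion-free lattice for which the conclusion had been established, even on the disc or the $2$-sphere.

We construct such lattices for every compact manifold. Say that an action by homeomorphisms on a topological manifold $M$, compact or not, with or without boundary, is \emph{of type $(m,b)$} if $\dim M\leq m$ and the induced group of automorphisms of $H_*(M;\F)$ has at most $b$ elements. If $M$ is compact, one pair $(m,b)$ serves for all actions on $M$. Actions on $\R^m$, on $S^m$, or by homeomorphisms isotopic to the identity on any $m$-manifold, are of type $(m,1)$.

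\begin{thm}\label{thm1}
For all $m,b\geq1$ there is an integer $n_0$ such that each of the following families contains a torsion-free group $\Gamma$ all of whose actions of type $(m,b)$ have finite image:
\begin{enumerate}
\item the subgroups of finite index in $\SL_n(\Z)$, for any given $n\geq n_0$;
\item the arithmetic subgroups of any given connected almost $\Q$-simple algebraic group of $\Q$-rank at least $n_0$;
\item the cocompact lattices in $\SL_n(\R)$, for any given $n\geq n_0$.
\end{enumerate}
In the last case the injectivity radius of $\Gamma\backslash\SL_n(\R)/\mathrm{SO}(n)$ can be taken arbitrarily large.
\end{thm}

This will be deduced from a statement about virtually abelian groups.

\begin{thm}\label{thm2}
For all $m,b\geq1$ there is a closed flat manifold whose fundamental group has no faithful action of type $(m,b)$.
\end{thm}

In particular, the torsion-free groups with no faithful action on the plane that Le Roux asked for \cite{LR} (compare \cite[\S4.2]{FS}) can be taken virtually abelian. Theorem~\ref{thm1} does not settle the whole conjecture. Our lattices are built for the purpose, and the proof says nothing about principal congruence subgroups of level at least $3$. Moreover $n_0$ is much larger than $m+2$; for $\R^m$ and $S^m$ it is of order $m^4$.

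Our starting point is the argument of Bonatti and Kolev \cite{BK}, who find a fixed point linked with a periodic orbit of a plane homeomorphism $f$ by following the direction of $f(x)-x$. (Their Lipschitz hypothesis was later removed by Le Calvez \cite{LC}.) Le Roux \cite{LR} observed that a conjugacy between $f$ and $f^{-1}$ forces this direction to make an odd number of half turns; he also showed that the Hantzsche--Wendt group has no free orientation-preserving action on the plane. We replace the half turn by a cohomology class, which makes sense in every dimension, and use its powers as in the Borsuk--Ulam theorem. They force fixed points to propagate around a cycle of generators, each of which inverts the next. Cyclic arguments of this kind occur in the non-orderability proofs of Witte \cite{Wit} and Hyde \cite{Hy}. We then adapt Borel's localization argument \cite{Bo}, with a use of Steenrod squares inspired by Dwyer and Wilkerson \cite{DW}.

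\section{The linking class of an action}

Manifolds are Hausdorff and second countable. Coefficients are in $\F$ unless indicated. Homology is singular, and cohomology is \v{C}ech cohomology, which agrees with singular cohomology on manifolds. We write $\Sq=\sum_i\Sq^i$ for the total Steenrod square.

A \emph{Bieberbach group} is a finitely generated, torsion-free, virtually abelian group $G$. Equivalently, it is the fundamental group of a closed flat manifold $BG=EG/G$. For a metrizable $G$-space $Y$, let $Y_G=(EG\times Y)/G$ be the suspension of the action, a bundle over $BG$ with fibre $Y$. Classes in $H^*(G)=H^*(BG)$, in particular homomorphisms $G\to\F$, are pulled back to $Y_G$ without change of notation. We use two standard facts.

\begin{itemize}
\item[(A)] Let $Z\subset Y$ be closed and invariant, and $\alpha,\beta\in H^*(Y_G)$. If $\alpha$ vanishes on $Z_G$ and $\beta$ on $(Y\setminus Z)_G$, then $\alpha\beta=0$. Indeed, by tautness, $\alpha$ vanishes on an open neighbourhood of $Z_G$.
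\item[(B)] If $Y$ is compact or is a manifold, there is a spectral sequence of $H^*(G)$-modules $E_2^{p,q}=H^p(G;H^q(Y))\Rightarrow H^{p+q}(Y_G)$, natural under restriction to subgroups.
\end{itemize}

Let $G$ act on a connected manifold $M$ without boundary, of dimension $m\geq1$. Let $F(M)$ and $P(M)$ be the spaces of ordered and of unordered pairs of distinct points of $M$. The \emph{linking class} of the action is the class $\lambda\in H^1(P(M)_G)$ of the double covering $F(M)_G\to P(M)_G$.

\begin{lem}\label{pairs}
Suppose that $\lambda^h=0$. Let $N$ be a Bieberbach group, $\theta:N\to G$ and $\chi:N\to\F$ homomorphisms, and $Z$ a metrizable $N$-space. Let $u,v:Z\to M$ be continuous maps that nowhere coincide and satisfy
\[
\bigl(u(gz),v(gz)\bigr)=
\begin{cases}
\bigl(\theta(g)u(z),\theta(g)v(z)\bigr)&\text{if }\chi(g)=0,\\
\bigl(\theta(g)v(z),\theta(g)u(z)\bigr)&\text{if }\chi(g)=1.
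\end{cases}
\]
Then $\chi^h=0$ in $H^*(Z_N)$.
\end{lem}

\begin{proof}
The map $z\mapsto\{u(z),v(z)\}$ is $\theta$-equivariant, so it induces a map $Z_N\to P(M)_G$. The pull-back of $F(M)$ to $Z$ is $Z\times\F$, with the action $g(z,e)=(gz,e+\chi(g))$. Hence $\lambda$ pulls back to $\chi$.
\end{proof}

Let $M^+=M\cup\{\infty\}$ be the one-point compactification, with $\infty$ isolated if $M$ is compact. Poincar\'e duality gives natural isomorphisms $H^q(M^+)=H^q_c(M)\cong H_{m-q}(M)$ for $q>0$. Thus $H^m(M^+)=\F$, and $H^q(M^+)=0$ for $q>m$.

\begin{defn}\label{untw}
The action is \emph{untwisted} if
\begin{enumerate}
\item $\lambda^{2m+1}=0$, and
\item some class $\mu\in H^m(M^+_G)$ restricts to the generator of $H^m(M^+)$ and satisfies $\Sq\mu=\mu$.
\end{enumerate}
\end{defn}

\begin{rem}
Let $G=\Z$ act on $\R^2$ through an orientation-preserving homeomorphism $f$. An orbit of period $2$ defines a loop in $P(\R^2)_G$ on which $\lambda$ takes the value $1$. This expresses that, along an isotopy from the identity to $f$, the two points make an odd number of half turns around each other.
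\end{rem}

\begin{xple}\label{ball}
If the bundle $M_G\to BG$ is topologically trivial, the action is untwisted: the classes in question can be pulled back from the fibres, and $\dim P(M)=2m$. By the Alexander trick, this covers every action on $\R^m$ by compactly supported homeomorphisms.
\end{xple}

\section{Some elementary properties of a family of Bieberbach groups}

From now on we fix $m\geq1$ and put
\[
h=2m+1,\qquad d=2h^3.
\]
Give $\R^{2d+1}$ the coordinates $t_i$ ($i\in\Z/2d$) and $s$. Let $a_i$ be the isometry defined by
\[
t_i\mapsto t_i+1,\qquad t_{i+1}\mapsto-t_{i+1},\qquad
s\mapsto\begin{cases}-s&\text{if }i=0,\\ 1-s&\text{if }i=d,\\ s&\text{otherwise,}\end{cases}
\]
the other coordinates being unchanged. Let $C$ be the group generated by the $a_i$. One checks on each coordinate that
\begin{equation}\label{rel}
\begin{aligned}
a_ia_{i+1}a_i^{-1}&=a_{i+1}^{-1},\\
a_ia_j&=a_ja_i\quad\text{if }j\neq i\pm1\text{ and }\{i,j\}\neq\{0,d\}.
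\end{aligned}
\end{equation}

An element $g\in C$ acts on each coordinate through the infinite dihedral group $\Dih=\{t\mapsto\pm t+k:k\in\Z\}$. Let $x_i(g)\in\F$ be the parity of $k$ for the coordinate $t_i$. Then $x_i$ is a homomorphism, and $x_i(a_j)=\delta_{ij}$.

\begin{lem}\label{bieb}
The group $C$ is a Bieberbach group, and $x_i^2=x_{i-1}x_i$ in $H^2(C)$.
\end{lem}

\begin{proof}
Comparing on generators, we see that $g$ acts on $t_i$ with sign $(-1)^{x_{i-1}(g)}$. On $s$ it acts with sign $(-1)^{x_0(g)+x_d(g)}$ and with a translation part of parity $x_d(g)$. If all the $x_i(g)$ vanish, $g$ is a translation; so $C$ is virtually abelian. If they all equal $1$, then $g$ acts on $s$ by an odd translation. Otherwise there is $i$ with $x_{i-1}(g)=0$ and $x_i(g)=1$, and $g$ acts on $t_i$ by an odd translation. Hence $C$ is torsion-free.

The group $\Dih$ is the free product of the groups generated by $t\mapsto-t$ and $t\mapsto1-t$, so the dual classes $\alpha,\beta\in H^1(\Dih)$ satisfy $\alpha\beta=0$. The action on $t_i$ pulls $\beta$ back to $x_i$ and $\alpha+\beta$ back to $x_{i-1}$. This gives the relation.
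\end{proof}

A \emph{chain} is a subgroup $\langle a_{i+1},\dots,a_{i+\ell}\rangle$ of $C$ with $\ell\leq d$. Chains are fundamental groups of real Bott manifolds, whose cohomology is well known (see \cite{KM}).

\begin{lem}\label{chain}
Let $N=\langle a_{i+1},\dots,a_{i+\ell}\rangle$ be a chain.
\begin{enumerate}
\item The relations \eqref{rel} between these generators form a presentation of $N$.
\item If $j_1\leq\dots\leq j_k\leq\ell$ and $j_r\geq r$ for all $r$, then $x_{i+j_1}\cdots x_{i+j_k}\neq0$ in $H^k(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The generators of $N$ do not include both $a_0$ and $a_d$. So the relations put every word in the form $a_{i+1}^{k_1}\cdots a_{i+\ell}^{k_\ell}$. If $k_r$ is the first nonzero exponent, this element translates $t_{i+r}$ by $k_r$. This proves (1).

It follows that $N$ is the semidirect product of $\langle a_{i+\ell}\rangle\cong\Z$ by the shorter chain. Its classifying space is therefore a circle bundle, and $x_{i+\ell}$ is nonzero on the fibre. By the Leray--Hirsch theorem and induction, the squarefree monomials in $x_{i+1},\dots,x_{i+\ell}$ form a basis of $H^*(N)$.

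If the monomial in (2) is not squarefree, take the least $r$ with $j_r=j_{r+1}$. By Lemma~\ref{bieb}, replacing $j_r$ by $j_r-1$ does not change the class. It also preserves the hypotheses, because $j_r\geq r+1$. After finitely many steps we reach a squarefree monomial.
\end{proof}

Now put
\[
G_0=C,\qquad G_{r+1}=(G_r\times G_r)\rtimes C,
\]
where $c\in C$ exchanges the two factors if $x_0(c)=1$, and acts trivially otherwise. We identify $G_r$ with the diagonal of $G_r\times G_r$, so that $C=G_0\subset G_1\subset\cdots$. Each $G_r$ is a Bieberbach group, generated by elements that are conjugate to their inverses. By induction it embeds in a permutational wreath product:
\begin{equation}\label{wr}
G_r\subset\Dih^D\rtimes\,\mathfrak S_D,\qquad D=(2^{r+1}-1)(2d+1).
\end{equation}

The use of diagonals to kill cohomology recalls the constructions of acyclic groups in \cite{BDH}. Say that an $\F G$-module has \emph{depth at most $\ell$} if it has a filtration by submodules with $\ell$ successive quotients, on each of which $G$ acts trivially.

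\begin{lem}\label{tower}
\leavevmode
\begin{enumerate}
\item If $V$ is an $\F G_{r+j\ell}$-module of depth at most $\ell$, the restriction map $H^p(G_{r+j\ell};V)\to H^p(G_r;V)$ is zero for $0<p<2^j$.
\item Every homomorphism from $G_{r+b}$ to a group of order at most $b$ is trivial on $G_r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A class in $H^*(G_{r+1})$ restricts to a symmetric tensor in $H^*(G_r)\otimes H^*(G_r)$, hence to a sum of terms $\alpha\otimes\beta+\beta\otimes\alpha$ and $\gamma\otimes\gamma$. Its restriction to the diagonal is therefore a square. By induction, the image of $H^*(G_{r+j})$ in $H^*(G_r)$ consists of $2^j$-th powers, so it is zero in degrees $0<p<2^j$. This gives the case $\ell=1$, since $H^p(G;V)=H^p(G)\otimes V$ when $V$ is trivial and $BG$ is compact.

In general, choose $V'\subset V$ of depth at most $\ell-1$ with $V/V'$ trivial. After restriction to $G_{r+j(\ell-1)}$, our class maps to zero in cohomology with coefficients in $V/V'$. It thus comes from a class with coefficients in $V'$, and induction applies.

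(2) Let $\rho$ be the homomorphism. Since $2^b>b$, we have $\rho(G_i)=\rho(G_{i+1})$ for some $r\leq i<r+b$. The last factor $C$ of $G_{i+1}$ commutes with the diagonal $G_i$, so its image is central in $\rho(G_{i+1})$. Hence $\rho(g,1)=\rho(1,g)$ for all $g\in G_i$. As the two factors commute, the homomorphism $g\mapsto\rho(g,1)$ has abelian image. This image has exponent at most $2$, because $G_i$ is generated by elements conjugate to their inverses. Thus $\rho(g,g)=\rho(g,1)^2=1$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

In the next three statements, $M$ is a connected $m$-manifold without boundary with an untwisted action of $C$. We write $X=\Fix(C)$ for the set of points fixed by all of $C$.

\begin{lem}\label{propag}
A point fixed by $h$ consecutive generators $a_{i+1},\dots,a_{i+h}$ belongs to $X$.
\end{lem}

\begin{proof}
Let $y$ be the point, $N$ the chain generated by these elements, and $a=a_{i+h+1}$. It suffices to show that $ay=y$, since we can then continue around $\Z/2d$.

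An element $g\in N$ conjugates $a$ to $a$ or to $a^{-1}$ according to the value of $x_{i+h}(g)$. If $ay\neq a^{-1}y$, then $N$ permutes these two points through $x_{i+h}$. Lemma~\ref{pairs}, with $Z$ a point and $\theta$ the inclusion, gives $x_{i+h}^h=0$ in $H^*(N)$. This contradicts Lemma~\ref{chain}. So $a^2y=y$, and $N$ fixes $ay$.

If $ay\neq y$, the chain $N'=\langle N,a\rangle$ permutes $y$ and $ay$ through $x_{i+h+1}$. Then $x_{i+h+1}^h=0$ in $H^*(N')$, which again contradicts Lemma~\ref{chain}.
\end{proof}

From here on let $N=\langle a_1,\dots,a_d\rangle$, and put
\[
\omega=\prod_{j=d-h+1}^{d}(x_{j-1}x_j)^h\in H^{2h^2}(N).
\]

\begin{lem}\label{local}
The class $\omega$ vanishes on $(M\setminus X)_N$.
\end{lem}

\begin{proof}
By Lemma~\ref{chain}(1) there is an endomorphism $\pi_j$ of $N$ that fixes $a_1,\dots,a_j$ and kills the other generators. Its kernel is $\langle a_{j+1},\dots,a_d\rangle$. Let $X_j$ be the fixed point set of this kernel, and $X_j'=X_j\cap\Fix(a_j^2)$.

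The closed set $X_j$ is $N$-invariant, and $g\in N$ acts on it as $\pi_j(g)$ does. For $j\geq2$, the element $\pi_j(g)$ conjugates $a_j$ to $a_j^{\pm1}$ according to $x_{j-1}(g)$, so $X_j'$ is also invariant. We obtain a filtration
\[
M=X_d\supset X_d'\supset X_{d-1}\supset\dots\supset X'_{d-h+1}\supset X_{d-h}=X,
\]
where the last equality is Lemma~\ref{propag}.

On $Z=X_j\setminus X_j'$, apply Lemma~\ref{pairs} with
\[
u(z)=a_jz,\qquad v(z)=a_j^{-1}z,\qquad\theta=\pi_j,\qquad\chi=x_{j-1}.
\]
It shows that $x_{j-1}^h$ vanishes on $Z_N$.

On $Z=X_j'\setminus X_{j-1}$, the element $a_j$ acts as an involution without fixed points. Moreover $\pi_j(g)=\pi_{j-1}(g)a_j^k$ with $k\equiv x_j(g)\pmod 2$. So the lemma applies with
\[
u(z)=z,\qquad v(z)=a_jz,\qquad\theta=\pi_{j-1},\qquad\chi=x_j,
\]
and $x_j^h$ vanishes on $Z_N$. Repeated use of (A) in $M\setminus X$ finishes the proof.
\end{proof}

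\begin{prop}\label{trivial}
Every untwisted action of $C$ on $M$ is trivial.
\end{prop}

\begin{proof}
Suppose that $X\neq M$, and let $X^+=X\cup\{\infty\}$. Since $M$ is connected, $H^m_c(M\setminus X)\to H^m_c(M)$ is onto. The long exact sequence gives $H^q(X^+)=H^q_c(X)=0$ for $q\geq m$.

Restrict the class $\mu$ of Definition~\ref{untw} to $M^+_N$. On $X^+_N=BN\times X^+$ it is a finite sum $\sum_i c_i\times\xi_i$, where the $c_i$ and $\xi_i$ are homogeneous and the $\xi_i$ are linearly independent. By the above, $1\leq\deg c_i\leq m$. Let $W$ be the linear span of the $c_i$, and $J\subset H^*(N)$ the ideal they generate.

\emph{We first show that $\omega\in J$.} If not, Poincar\'e duality on $BN$ provides a class $\alpha$ orthogonal to $J$ but not to $\omega$. Since $J$ is an ideal, $\alpha J=0$, whereas $\alpha\omega\neq0$. Thus $\alpha\mu$ vanishes on $X^+_N$. By Lemma~\ref{local} and (A), $\alpha\omega\mu=0$ in $H^*(M^+_N)$.

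But multiplication by $\mu$ is injective on $H^*(N)$. Indeed, no differential of (B) arrives in the top row $q=m$, so $E_\infty^{p,m}\subset E_2^{p,m}=H^p(N)$; and for $\beta\in H^p(N)$ the product $\beta\mu$ is represented there by $\beta$. This contradiction shows that $\omega\in J$.

\emph{We next show that $\omega\notin J$.} The equality $\Sq\mu=\mu$ and the Cartan formula give
\[
\sum_i\Sq c_i\times\Sq\xi_i=\sum_ic_i\times\xi_i .
\]
The map $\Sq$ is injective, so the $\Sq\xi_i$ are linearly independent. It follows that $\Sq c_i\in W$ for each $i$. As $W$ is graded, it contains the top component $c_i^2$ of $\Sq c_i$. Squaring is additive, so $W$ is stable under squaring.

Let $e$ be the power of $2$ with $m<e\leq2m$. Then $c_i^e$ lies in $W$ and has degree greater than $m$, so it is zero. Consequently $z^e=0$ for every $z\in J$. On the other hand, $\omega^e$ is a monomial in the $x_j$ with $d-h\leq j\leq d$, of degree
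\[
2h^2e\leq2h^2(h-1)\leq d-h.
\]
It is nonzero by Lemma~\ref{chain}(2). So $\omega\notin J$, a contradiction.
\end{proof}

By Example~\ref{ball}, this already shows that $C$ has no nontrivial action on the $m$-ball fixing the boundary pointwise. The groups $G_r$ reduce the general case to the untwisted one.

\begin{lem}\label{untwist}
There is an integer $k$, depending only on $m$, with the following property. If $G_k$ acts on a connected $m$-manifold $M$ without boundary, trivially on $H_*(M)$, then the action of $C=G_0$ is untwisted.
\end{lem}

\begin{proof}
The action on $H^*(M^+)$ is trivial by Poincar\'e duality. Duality also gives a natural isomorphism $H_{q+1}(M\times M,F(M))\cong H_{q+1-m}(M)$. So the exact sequence
\[
H_{q+1}(M\times M,F(M))\to H_q(F(M))\to H_q(M\times M)
\]
shows that $H_q(F(M))$ has depth at most $2$. The Gysin sequence
\[
H_q(F(M))\to H_q(P(M))\to H_{q-1}(P(M))
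\]
then shows that $H_q(P(M))$ has depth at most $2(q+1)$. It vanishes for $q>2m$. Passing to duals, all the modules $H^q(Y)$, for $Y=M^+$ or $Y=P(M)$, have depth at most $2h$.

Choose $j$ with $2^j>h$, and put $K_i=G_{2hji}$ and $k=2hj(h+m)$. Thus $K_0=C$ and $K_{h+m}=G_k$. By Lemma~\ref{tower}(1), restriction from $K_{i+1}$ to $K_i$ is zero on the terms $E_2^{p,q}$ of (B) with $0<p\leq h$. It is then zero in these positions on all later pages. This has two consequences.

First, suppose that the generator of $E_2^{0,m}=H^m(M^+)$ survives to the page $E_r$ for $K_{i+1}$, where $2\leq r\leq m+1$. Its differential lies in column $r\leq h$, so for $K_i$ it survives to $E_{r+1}$. After $m$ restrictions we obtain a class $\mu\in H^m(M^+_{K_h})$ extending the generator.

Second, a class of filtration at least $p$, with $1\leq p\leq h$, has filtration at least $p+1$ after one restriction. So a class in $H^*(Y_{K_h})$ that has degree at most $h$ and vanishes on the fibre $Y$ must vanish on $Y_C$. For reasons of dimension, this applies to $\lambda^h$ and to $\Sq^i\mu$ for $1\leq i\leq m$.
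\end{proof}

We can now prove Theorem~\ref{thm2}, with the Bieberbach group $G_{k+b}$. Consider an action of this group of type $(m,b)$ on $M$. By Lemma~\ref{tower}(2), $G_k$ acts trivially on $H_*(M)$. It therefore preserves each component of $M$ and acts trivially on its homology. Take the interior of a component and multiply it by a Euclidean space, with trivial action, to reach dimension $m$. By Lemma~\ref{untwist} and Proposition~\ref{trivial}, $C$ acts trivially on the result. The interior of $M$ is dense, so $C$ acts trivially on $M$. \qed

\begin{rem}\label{bounds}
For $M=\R^m$, the group $G_j$ with $m<2^j\leq2m$ is enough. Indeed $P(\R^m)\simeq\R P^{m-1}$, so by Leray--Hirsch $\lambda^m=\sum_{i=1}^m\beta_i\lambda^{m-i}$ with $\beta_i\in H^i(G_j)$. Likewise the Thom class $\mu$ satisfies $\Sq^i\mu=w_i\mu$ with $w_i\in H^i(G_j)$. For $1\leq i\leq m$ these coefficients vanish on $C$ by Lemma~\ref{tower}(1). In \eqref{wr} we then have $D=O(m^4)$. The same order of magnitude holds for $S^m$, since an action on $S^m$ extends radially to $\R^{m+1}$.
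\end{rem}

\begin{rem}
The group in Theorem~\ref{thm2} must depend on $b$ when $m\geq2$. Let $G$ be a Bieberbach group with translation subgroup $T$. Let $G/T$ act freely on a closed surface, and choose a disc with disjoint translates. The free abelian group $T$ acts faithfully on this disc, fixing its boundary. Putting the induced action on the union of the translates gives a faithful action of $G$ on the surface.
\end{rem}

\section{Proof of Theorem \ref{thm1}}

We must enlarge a Bieberbach group to a lattice without creating torsion. For virtually unipotent subgroups, a result of this kind is due to McReynolds \cite{McR}.

\begin{lem}\label{selberg}
Let $\Lambda$ be a subgroup of $\GL_\nu(\Z)$, let $G\subset\Lambda$ be a Bieberbach group, and let $\Lambda_0$ be a normal subgroup of finite index in $\Lambda$. Then $\Lambda_0$ contains a subgroup $\Lambda_2$, normal and of finite index in $\Lambda$, such that $G\Lambda_2$ is torsion-free.
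\end{lem}

\begin{proof}
Every virtually polycyclic subgroup of $\GL_\nu(\Z)$ is closed in the congruence topology \cite[Chapter 4, Theorem 5]{Se}. Hence every subgroup of finite index in $G$ contains the intersection of $G$ with some principal congruence subgroup. Recall also that principal congruence subgroups of level at least $3$ are torsion-free.

We can thus choose $\Lambda_1\subset\Lambda_0$, torsion-free and normal of finite index $e$ in $\Lambda$, such that $T=G\cap\Lambda_1$ is abelian. We can then choose $\Lambda_2\subset\Lambda_1$, normal of finite index in $\Lambda$, such that $G\cap\Lambda_2$ consists of $e$-th powers of elements of $T$.

Suppose that $\gamma\in g\Lambda_2$, with $g\in G$, has prime order $p$. Then $\gamma\notin\Lambda_1$, so $p$ divides $e$. Since $g^p\in G\cap\Lambda_2$, we have $g^p=t^p$ for some $t\in T$. The elements $t$ and $gtg^{-1}$ of the free abelian group $T$ have the same $p$-th power, so they are equal. Hence $(gt^{-1})^p=1$, and $g=t$ because $G$ is torsion-free. This puts $\gamma$ in $\Lambda_1$, a contradiction.
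\end{proof}

Let $G=G_{k+b}\subset\Dih^D\rtimes\,\mathfrak S_D$ be the group of Theorem~\ref{thm2}, and let $n_0=2D+1$. In each of the three cases it suffices to embed $G$ in a group $\Lambda$ of the given family that is linear over $\Z$. Lemma~\ref{selberg} then gives a torsion-free subgroup $\Gamma=G\Lambda_2$ of finite index in $\Lambda$. The kernel of an action of $\Gamma$ of type $(m,b)$ is nontrivial by Theorem~\ref{thm2}, hence infinite. By the theorem of Margulis \cite{Ma}, a normal subgroup of an arithmetic subgroup of an almost $\Q$-simple group of real rank at least $2$ is finite or of finite index. So the action has finite image.

\emph{Case (1).} The group $G$ consists of affine automorphisms of $\Z^D$, so it lies in $\GL_{D+1}(\Z)$. The map $g\mapsto\operatorname{diag}(g,\det g)$ embeds it in $\SL_{D+2}(\Z)\subset\SL_n(\Z)=\Lambda$.

\emph{Case (2).} Let $\mathbf H\subset\GL_\nu$ be the algebraic group, of $\Q$-rank $r\geq n_0$. By \cite[Th\'eor\`eme 7.2]{BT}, it contains a $\Q$-split semisimple subgroup with irreducible root system of rank $r$. As $r>8$, this system is classical and its diagram contains $A_{r-1}$. So there is a $\Q$-morphism $\SL_{D+2}\to\mathbf H$ with finite kernel, which is injective on the torsion-free group $G$. The image of $\SL_{D+2}(\Z)$ preserves a lattice in $\Q^\nu$, because the image of a congruence subgroup preserves $\Z^\nu$. Take for $\Lambda$ the stabilizer of this lattice in $\mathbf H(\Q)$.

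\emph{Case (3).} Let $\zeta=2^{1/4}$, and let $\tau$ be the automorphism $\zeta\mapsto-\zeta$ of $\Z[\zeta]$. The group
\[
\Lambda=\{g\in\SL_n(\Z[\zeta]):\tau(g)^{\mathsf T}g=1\}
\]
is a standard cocompact arithmetic lattice in $\SL_n(\R)$ (see \cite[\S6.8]{Mo}), and it embeds in $\GL_{4n}(\Z)$. Since $(\zeta-1)(\zeta+1)(\zeta^2+1)=1$, the number $\varepsilon=(\zeta+1)/(\zeta-1)$ is a unit. It satisfies $\varepsilon>1$ and $\tau(\varepsilon)=\varepsilon^{-1}$. For any integer $c\geq1$, the assignments
\[
(t\mapsto t+1)\longmapsto\begin{pmatrix}\varepsilon^c&0\\0&\varepsilon^{-c}\end{pmatrix},
\qquad
(t\mapsto-t)\longmapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
define a faithful representation of $\Dih$. Using $D$ such blocks, permuted by $\mathfrak S_D$, and one more diagonal entry $\pm1$ to correct the determinant, we embed $\Dih^D\rtimes\,\mathfrak S_D$, hence $G$, in $\Lambda$.

It remains to make the injectivity radius large. Let $R>0$. By cocompactness, only finitely many conjugacy classes of $\Lambda$ move some point of the symmetric space by less than $R$. By residual finiteness, there is a normal subgroup $\Lambda_0$ of finite index whose nontrivial elements move every point by at least $R$. Take $c=[\Lambda:\Lambda_0]$, so that the translations in $G$ are sent into $\Lambda_0$, and let $\Gamma=G\Lambda_2$ be given by Lemma~\ref{selberg}.

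Put $\kappa=2^DD!$. The $\kappa$-th power of every element of $G$ is a translation. So for $\gamma\in\Gamma\setminus\{1\}$ we have $\gamma^\kappa\in\Lambda_0\setminus\{1\}$, and $\gamma$ moves every point by at least $R/\kappa$. Since $\kappa$ does not depend on $R$, the proof is complete. \qed

\end{document}
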